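\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\RT}{\mathrm{RT}}
\newcommand{\Ex}{\mathrm{Ex}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}

\title{A sharp upper bound for Turaev--Viro invariants\\ in terms of volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Turaev--Viro invariants of every compact orientable $3$-manifold $M$ with empty or toroidal boundary have growth rate at most $v_3\|M\|$. This is the upper half of the volume conjecture of Chen--Yang and Detcherry--Kalfagianni. It holds in particular for all closed hyperbolic $3$-manifolds. The proof compares the quantum $6j$-symbols at two consecutive levels, where the Murakami--Ushijima volume formula appears as a multiplier, and then applies a maximum principle and a discrete Bochner inequality.
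\end{abstract}

\begin{flushleft}\small
{\bf Keywords:} Turaev--Viro invariant, volume conjecture, quantum $6j$-symbol, hyperbolic tetrahedron.\\
{\bf 2020 Mathematics Subject Classifications:} primary: 57K31; secondary: 57K16, 57K32.
\end{flushleft}

\section{Introduction}

A central question of quantum topology is whether the Turaev--Viro invariants of a closed hyperbolic $3$-manifold determine its volume. The question grew out of Kashaev's conjecture for knots \cite{ka}, and it led Murakami and Ushijima \cite{mu} to their formula for the volume of a tetrahedron with given edge lengths. Chen and Yang \cite{cy} found the appropriate root of unity and conjectured that the exponential growth rate of the invariants equals the volume. Detcherry and Kalfagianni \cite{dk} extended the conjecture to non-hyperbolic manifolds by means of the simplicial volume. Equality has been proved for special families; see for example \cite{dky,oh,bdky,sh,mwyy,mwy}. For an arbitrary manifold, \cite{dk} bounds the growth rate by about $8.4\times10^9$ times the simplicial volume.

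Here we prove the upper bound with the conjectured constant, for all manifolds. We do not prove the opposite inequality.

The terms of the state sum are exponentially larger than their total, so it does not help to estimate them one by one. Instead we put small colours on the edges of a fine triangulation, as in \cite{bgm,ya}. The invariant is then a sum of squares. Wherever its growth rate, as a function of these colours, is touched from above by a smooth function, the gradient gives the edge lengths of hyperbolic tetrahedra. We show that the growth rate is at most their total volume. A Bochner inequality bounds this volume, and a suitable test function finishes the proof.

Several ingredients have relatives in the literature. Our comparison of consecutive levels is in the spirit of quantum modularity \cite{gz}. It uses the reflection symmetry of the $b$-$6j$ symbol \cite{tv,lmswy}, which was used in \cite{mwyy} to cancel Fourier coefficients. The Bochner inequality is a discrete relative of Weitzenb\"ock formulae for complex connections \cite{co,mw}. Its local input is the Hessian of the volume of a polytope; compare \cite{iz}.

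\section{Upper bounds for Turaev--Viro invariants}

For an odd integer $r\ge5$ we put
\[
N=r/2,\qquad h=\pi/N,\qquad \{x\}=2\sin hx,\qquad \{n\}!=\{1\}\cdots\{n\}.
\]
Let $M$ be a closed oriented $3$-manifold with a simplicial triangulation, and let $E$ be the set of edges. Take $j\in\Z^E$. For a tetrahedron $\tau$ with faces $123$, $156$, $246$, $345$ we put
\begin{gather*}
T_1=j_1+j_2+j_3,\quad T_2=j_1+j_5+j_6,\quad T_3=j_2+j_4+j_6,\quad T_4=j_3+j_4+j_5,\\
Q_1=j_1+j_2+j_4+j_5,\quad Q_2=j_1+j_3+j_4+j_6,\quad Q_3=j_2+j_3+j_5+j_6,\quad Q_4=r-2.
\end{gather*}
We call $j$ \emph{admissible} if $T_i\le Q_m$ for all $i,m$ and $\tau$. In that case we define
\[
f_\tau=\sum_{z=\max T_i}^{\min Q_m}\frac1{\prod_i\{z-T_i\}!\prod_m\{Q_m-z\}!},\qquad
\Delta_F=\prod_m\{Q_m-T_i\}!,
\]
where $F$ is the $i$th face. For other $j$ we put $f_\tau=0$. Finally, for $k\in\Z^E$, let
\begin{equation}\label{Y}
w(j)=\prod_F\Delta_F\prod_\tau f_\tau,\qquad
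Y(k)=\sum_{j\ \mathrm{admissible}}w(j)\prod_{e\in E}\{(2j_e+1)k_e\}.
\end{equation}
Since $\sum_{n=1}^{r-1}\bigl|\log|\{n\}|\bigr|=O(r)$, there is an absolute constant $C$ with
\begin{equation}\label{trivial}
|Y(k)|\le \exp\bigl(Cr\cdot\#\{\text{tetrahedra}\}\bigr).
\end{equation}

A \emph{harmless factor} is one that depends only on $r$ and the triangulation, and whose modulus lies between two powers of $r$. By Racah's formula and the identity $(-1)^z\{z+1\}!\{r-2-z\}!=\pm r$, the number $Y(1,\dots,1)$ is the Turaev--Viro invariant $\TV_r(M)$ at $q=e^{2\pi i/r}$, up to a harmless factor. For a compact manifold, with or without boundary, we write
\[
\mathrm{LTV}(M)=\limsup_{r\to\infty,\ r\ \mathrm{odd}}\frac{2\pi}r\log|\TV_r(M)|.
\]
Let $\|M\|$ be the simplicial volume and $v_3$ the volume of the regular ideal tetrahedron. The following is known.

\begin{thm}[\cite{dk}]
There is a universal constant $C$ such that $\mathrm{LTV}(M)\le C\|M\|$ for every compact orientable $3$-manifold $M$ with empty or toroidal boundary.
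\end{thm}

Our main theorem gives the best constant.

\begin{thm}\label{main}
Every compact orientable $3$-manifold $M$ with empty or toroidal boundary satisfies
\[
\mathrm{LTV}(M)\le v_3\|M\|.
\]
\end{thm}

Equality holds for the examples cited in the introduction. Let $\RT_r$ denote the $SO(3)$ Reshetikhin--Turaev invariant and $DM$ the double of $M$. Up to harmless factors we have $\TV_r(M)=|\RT_r(M)|^2$ for closed $M$, and $\TV_r(M)=\RT_r(DM)$ in general \cite{bp,dky}. Hence
\begin{equation}\label{double}
\mathrm{LTV}(DM)=2\,\mathrm{LTV}(M),
\end{equation}
and Theorem~\ref{main} has the following consequence.

\begin{cor}
Let $M$ be an orientable hyperbolic $3$-manifold which is closed, or cusped of finite volume, or compact with totally geodesic boundary. Then $\mathrm{LTV}(M)\le\vol(M)$. If $M$ is closed, then $\limsup\frac{4\pi}r\log|\RT_r(M)|\le\vol(M)$.
\end{cor}

From now on $M$ is closed.

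\section{The state sum as a norm}

In this section we collect what we need from the $SO(3)$ theory with Kauffman variable $e^{\pi i/r}$; see \cite{bhmv,mv}.

Let $M^\circ$ be $M$ minus small balls about the vertices $v$, with boundary spheres $S_v$. An edge $e$ doubles to a knot $c_e\subset DM^\circ$, framed by an adjacent face. Let $L$ be a framed link in the complement of these knots. We define $Y_L(k)$ as $(-1)^{\sum(k_e-1)}$ times the invariant of $DM^\circ$ in which $L$ has colour $1$ and $c_e$ has colour $k_e-1$. The Chebyshev recursion extends $Y_L$ to a function on $\Z^E$ that is odd in each variable. Writing $c_e$ also for a parallel copy, and $e$ for a basis vector of $\Z^E$, we have
\begin{equation}\label{shift}
Y_{c_eL}(k)=-Y_L(k+e)-Y_L(k-e).
\end{equation}

The complement of the $c_e$ is glued along pairs of pants from the doubles $H_\tau$ of the truncated tetrahedra. Each $H_\tau$ is the exterior of a tetrahedral graph in $S^3$. By the gluing axiom, $Y_\emptyset=Y$ after normalization by a harmless factor \cite{bgm,ya}. For $L\subset\bigcup H_\tau$, the same axiom shows that $Y_L$ is the sum \eqref{Y} with $L$ inserted in the tetrahedral graphs.

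\subsection*{Positivity}

Suppose that a sphere meets strands of total colour less than $r/3$. All quantum integers involved are then positive, so the Hermitian form on its vector space is definite, of sign $(-1)^{\text{total}/2}$. We regard this space as a Hilbert space. Braidings, twists and changes of fusion basis are unitary, and a cap or cup of colour $n$ has norm at most $\sqrt{n+1}$.

Assume that $k_e\ge1$ and that $\sum_{e\ni v}k_e<r/4$ for every $v$. Let $\mathsf t$ be a linear combination of fixed tangles in $M^\circ$ with the same $2n$ endpoints, and let $\bar{\mathsf t}$ be its conjugate mirror image. The coloured edges and $\mathsf t$ define a vector $Z(k;\mathsf t)$ in the tensor product of the spaces of the $S_v$. With a suitable normalization,
\begin{equation}\label{pos}
(-1)^nY_{\mathsf t\cup\bar{\mathsf t}}(k)=\|Z(k;\mathsf t)\|^2.
\end{equation}
Here a sign depending only on $r$ has been absorbed into $w$. In particular $Y(k)\ge0$.

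\begin{prop}\label{bounded}
For each $L$ there is a constant $C$ such that $|Y_L(k)|\le C\sum_{|d|\le C}|Y(k+d)|$ for all large $r$ and all $k$ as above.
\end{prop}

\begin{proof}
Write $L=\mathsf t_1\cup\bar{\mathsf t}_2$. By the Cauchy--Schwarz inequality it suffices to bound $\|Z(k;\mathsf t)\|^2$. Push $\mathsf t$ off the dual graph. It then consists of strands parallel to the edges and of tangles in collars of the $S_v$. Fusing the parallel strands with the edges writes $Z(k;\mathsf t)$ as a bounded number of terms $O\,Z(k+d)$. Each operator $O$ is composed of a bounded number of crossings, fusions, and caps and cups of colour $1$, so its norm is bounded.
\end{proof}

\subsection*{A skein in one tetrahedron}

The edges $2,3,5,6$ span a disc in the truncated tetrahedron. Its double is a four-holed sphere $\Sigma$, and $H_\tau=\Sigma\times[0,1]$. The doubled diagonals of the disc are $c_1$ and $c_4$. Let $\mathsf t_1$ be the pair of arcs in the disc parallel to the edges $2,5$, and let $\mathsf t_2$ be the pair parallel to $3,6$. In the skein algebra of $\Sigma$ (see \cite{bup}) we put
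\[
X_\tau=\frac{c_4c_1-c_1c_4}{\{1\}}=\pm i\,(\mathsf t_1\cup\bar{\mathsf t}_2-\mathsf t_2\cup\bar{\mathsf t}_1).
\]
Thus
\begin{equation}\label{squares}
c_2c_5+c_3c_6\pm X_\tau\ \text{ are the skeins }\ \mathsf t\cup\bar{\mathsf t}\ \text{ for }\ \mathsf t=\mathsf t_1\pm i\mathsf t_2 .
\end{equation}
Modulo $h$ the algebra is commutative, and the Fricke relation reads $X_\tau^2\equiv\mathcal P(c_1,\dots,c_6)$ for a polynomial $\mathcal P$.

Regard $f=f_\tau$ as a function of $j_1$, write $f_\pm=f(j_1\pm1)$, and put
\[
\Pi_+=\prod_{m\le2<i}\{Q_m-T_i+1\},\qquad \Pi_-=\prod_{i\le2<m}\{Q_m-T_i+1\}.
\]
The curve $c_1$ acts as multiplication by $-2\cos h(2j_1+1)$. The curve $c_4$ acts by the three-term recurrence of the $q$-Racah polynomials \cite{kr}. In it the coefficients of $f_+$ and $f_-$ are $\Pi_+/(\{2j_1+1\}\{2j_1+2\})$ and $\Pi_-/(\{2j_1+1\}\{2j_1\})$. So inserting $X_\tau$ replaces $f$ by
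\[
Df=\frac{\Pi_+f_+-\Pi_-f_-}{\{2j_1+1\}} .
\]

\section{A relationship between consecutive levels}

In this section a prime refers to level $r+2$, so that $N'=N+1$. Let $S$ be the double sine function with periods $N,N'$. Its poles are at $-pN-mN'$ with $p,m\ge0$, and
\[
S(x+N)=\{x\}'S(x),\qquad S(x+N')=\{x\}S(x),\qquad S(x)S(N+N'-x)=1.
\]
Put $g(x)=S(x+N')$ and $c=g(0)=\sqrt{N'/N}$. Then
\begin{equation}\label{g}
g(x+N)=-\{x\}'g(x),\quad g(x+N')=-\{x+1\}g(x),\quad g(x)g(-1-x)=1.
\end{equation}
It follows that, for integers $n,a$ with $0\le n<r$ and $0\le n-a<r+2$,
\begin{equation}\label{fact}
g(n+aN)=(-1)^{a(a+1)/2}\,c\,\frac{\{n\}!}{\{n-a\}'!}.
\end{equation}

For $u\in\mathbb C^6$ we now let $T_i,Q_m$ denote the values at $j_e=u_e-\frac12$, except that $Q_4=-2$. We define
\begin{gather*}
\Gamma_F=\prod_m g(Q_m-T_i)^{-1},\qquad
I(y)=\prod_iS(y-T_i+N')\prod_mS(Q_m-y),\qquad \beta=\int I\,dy,\\
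\alpha=\frac{\Pi_+^*\,\beta(u_1+N')-\Pi_-^*\,\beta(u_1-N')}{\{2u_1\}},\qquad
\Pi^*_+=\prod_{i\le2<m}\{Q_m-T_i\},\quad \Pi^*_-=\prod_{m\le2<i}\{Q_m-T_i\}.
\end{gather*}
The contour runs upwards, with the poles coming from the $T_i$ on its left and those from the $Q_m$ on its right. The integrand decays like $e^{-2(h+h')|\Im y|}$.

We call a hyperplane \emph{remote} if it has the form $\mathcal L(u)=aN+b$, where $\mathcal L$ is an integral linear form, $a\in\Z\setminus\{0\}$ and $b\in\frac12\Z$. Its \emph{factor} is $h(\mathcal L(u)-aN-b)$. In the variable $x=hu$ this tends to $\mathcal L(x)-a\pi$, which does not vanish for imaginary $x$.

\begin{prop}\label{sym}
\begin{enumerate}
\item The reflection $u_e\mapsto-u_e$ inverts $\Gamma_F$ for each of the two faces $F$ containing $e$. It multiplies both $\alpha$ and $\beta$ by the product of these two $\Gamma_F$.
\item On any polydisc in $x$, the functions $\Gamma_F$, $\alpha/N$ and $\beta/N$ become holomorphic in $(x,h)$ near $h=0$ after multiplication by finitely many factors of remote hyperplanes.
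\end{enumerate}
\end{prop}

\begin{proof}
Put $\gamma(x)=g(x-\frac12)$, so that $\gamma(x)\gamma(-x)=1$. For the face $123$ we have $\Gamma_F=\prod\gamma(\pm u_1\pm u_2\pm u_3)$, the product being over signs with an even number of minuses. This gives the first claim.

The function $\beta\prod_F\Gamma_F^{1/2}$ is a constant multiple of the $b$-$6j$ symbol with $b^2=N/N'$ and arguments $\frac12(b+b^{-1})+u_e/\sqrt{NN'}$. That symbol is invariant under each reflection \cite[Proposition~3.4]{lmswy}, \cite{tv}. This proves the claim for $\beta$.

Consider a face containing the edge $1$, and let $s,d$ be the sum and the difference of its other two variables. Write $[x,y]=\{x+y\}\{x-y\}$. The face contributes
\[
[u_1+\tfrac12,d],\qquad[u_1+\tfrac12,s],\qquad[u_1-\tfrac12,s],\qquad[u_1-\tfrac12,d]
\]
to $\Pi_+,\Pi_+^*,\Pi_-,\Pi_-^*$ respectively. By \eqref{g}, the quotient $\Gamma_F(u_1\pm N')/\Gamma_F$ is its contribution to $\Pi_\pm^*/\Pi_\pm$. Hence each term in the numerator of $\alpha$ transforms like $\beta$ when $e\ne1$. When $e=1$ the two terms are also exchanged, and $\{2u_1\}$ changes sign. This proves (1).

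The function $S$ is meromorphic in its argument and its periods, and is invariant under their common scaling. The poles of $\Gamma_F$ are remote. Those of $\beta$ arise from pinching; they are simple and lie on the remote hyperplanes $Q_m-T_i=-N'-pN-nN'$ with $p,n\ge0$. The only poles of $\beta(u_1\pm N')$ which are not remote are cancelled by $\Pi^*_\pm$. Finally, the numerator of $\alpha$ vanishes at $u_1=0$ by (1).
\end{proof}

\begin{prop}\label{local}
Let $j$ and $j'$ be admissible colourings of a tetrahedron at levels $r$ and $r+2$. Suppose that one $T_i$ is maximal for both, and that one $Q_m$ is minimal for both. Put $u=j+\frac12+(j-j')N$. If $\alpha$ and $\beta$ are holomorphic at $(u,N)$, then
\[
f'(j')=\frac{\alpha(u)f(j)-\beta(u)Df(j)}{2iNc^8\cos h},\qquad \Delta'_F(j')=-c^4\,\Gamma_F(u)\,\Delta_F(j).
\]
\end{prop}

\begin{proof}
Let $\nu=j-j'$. Then $T_i=T_i(j)+a_iN$ and $Q_m=Q_m(j)+b_mN$, where $b_4=-2$ and the other $a_i,b_m$ are the corresponding sums of the $\nu_e$. We apply \eqref{fact}. For a face with $a_i=a$, the four shifts are $-2-a$ and the three numbers $a-2\nu_e$. Their signs multiply to $-1$, which proves the second formula.

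Let $T_*$ and $Q_*$ be the extreme parameters, and put
\[
A(y)=\prod_m\{y-Q_m\},\quad B(y)=\prod_i\{y-T_i\},\quad R=AI=\prod_ig(y-T_i)\prod_mg(Q_m-y).
\]
We have $\sum b_m=\sum a_i-2$, and $\sum a_i^2+\sum b_m^2$ is divisible by $4$. So \eqref{fact} shows that the first terms $t_0$ of $f$ and $t_0'$ of $f'$ satisfy $R(T_*)\,t_0=-c^8t_0'$. Moreover
\begin{equation}\label{wall}
Q_*-T_*=nN'-n'N,
\end{equation}
where $n+1$ and $n'+1$ are the numbers of terms. Index the terms of $f$ as $t(z)$, with $z=T_*,\dots,T_*+n$. Then $t(z+1)/t(z)=A(z)/B(z+1)$, and similarly for $f'$. So $f/t_0$, $f_\pm/t_0$ and $f'/t_0'$ are trigonometric expressions that are holomorphic at our parameters. By continuity, we may assume that $N$ is irrational and that $u$ is a generic point of the hyperplane \eqref{wall}.

By \eqref{g},
\[
\frac{R(y+N')}{R(y)}=\frac{B(y+1)}{A(y)},\qquad \frac{R(y-N)}{R(y)}=\frac{A'(y)}{B'(y+1)}.
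\]
For an $N$-periodic function $\chi$, put $\delta\chi(y)=B(y+1)\chi(y+1)-A(y)\chi(y)$. Then
\begin{equation}\label{tele}
I\,\delta\chi=(R\chi)(y+N')-(R\chi)(y).
\end{equation}
Suppose that $\chi\to0$ as $\Im y\to\pm\infty$. Then $R\chi$ decays exponentially. Also $\delta\chi$ is bounded at infinity, because $\sum Q_m-\sum T_i=-2$ makes its leading terms cancel. Let
\[
C(y)=\sum_zt(z)\cot h(y-z),\qquad \psi_i(y)=\cot h(y-T_i).
\]
The function $\delta C$ is entire. Choose $i$ with $T_i\ne T_*$. We compute $J=\int I\,\delta(C-f\psi_i)\,dy$ in two ways.

By \eqref{tele}, $J/2\pi i$ is a sum of residues of $R\,(C-f\psi_i)$, one for each class modulo $N'$. The representative $y$ of a class is chosen so that the left poles of the integrand in the class lie in $y-N'\Z_{>0}$ and the right poles lie in $y+N'\Z_{\ge0}$. A class with poles on one side only contributes nothing. This leaves the points $T_*+pN+mN'$. Among them the left poles have $m\le-1$ and the right poles have $m\ge n$, so we take $m=0$. At these points $R$ is regular, and it vanishes unless $-n'\le p\le0$. Hence
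\begin{equation}\label{J1}
J=2iN\,t_0\sum_{p=0}^{n'}R(T_*-pN)=-2iNc^8f'.
\end{equation}

Next write $A=A_1A_2$ and $B=B_1B_2$, where $A_1=\{y-Q_1\}\{y-Q_2\}$ and $B_1=\{y-T_1\}\{y-T_2\}$. Put
\[
\psi=\frac{A_2(T_2)\psi_1-A_2(T_1)\psi_2}{A_2(T_2)-A_2(T_1)}.
\]
The denominator equals $-\{2u_1+1\}\{T_1-T_2\}$. Comparing the poles at $T_1$ and $T_2$ and using Liouville's theorem, we obtain
\begin{equation}\label{K}
\delta(C-f\psi)=K-\frac{2\Pi_+^*f}{\{2u_1+1\}}\cdot\frac{A_1}{B_1}
\end{equation}
for a constant $K$. Evaluation at $Q_m$ gives $K=B(Q_m+1)\,(C-f\psi)(Q_m+1)$ for $m=1,2$. On the other hand $f_+=\sum_zt(z)B_1(z)/A_1(z-1)$. (If $Q_m=Q_*$, both of these sums over $z$ include the term $z=Q_*+1$, understood as a limit.) By partial fractions,
\[
\frac{B_1(z)}{A_1(z-1)}=-\sum_{m=1}^2\frac{B_1(Q_m+1)}{2\{Q_m-Q_{3-m}\}}\bigl(\cot h(Q_m+1-z)-\psi(Q_m+1)\bigr);
\]
the constant term is fixed by the vanishing of the left side at $T_1$ and $T_2$. Therefore
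\[
f_+=-\frac K{2\{Q_1-Q_2\}}\Bigl(\frac1{B_2(Q_1+1)}-\frac1{B_2(Q_2+1)}\Bigr)=\frac{K\{2u_1+1\}}{2\Pi_+}.
\]
For generic $u\in\mathbb C^6$ we have $\int IA_1/B_1\,dy=\beta(u_1+N')$, and the residue count above gives $\int I\,\delta(\psi-\psi_i)\,dy=0$. The combination of these two integrands that occurs in $J$ has no extra pole at $T_*$, so its integral is continuous up to the hyperplane \eqref{wall}. Thus \eqref{K} yields
\[
\{2u_1+1\}J=2\Pi_+f_+\,\beta-2\Pi_+^*\,\beta(u_1+N')f .
\]
Exchanging the indices $1,2$ with $3,4$ gives
\[
-\{2u_1-1\}J=2\Pi_-f_-\,\beta-2\Pi_-^*\,\beta(u_1-N')f .
\]
Subtracting, we get $J\cos h=\beta\,Df-\alpha f$. Together with \eqref{J1} this proves the first formula.
\end{proof}

We now pass to the whole triangulation. For $0\le j_e\le N-\frac32$ put $W(j+\frac12)=w(j)$, with the value $0$ if $j$ is not admissible. Extend $W$ to $(\frac12\Z)^E$ as a function which is odd and $N$-periodic in each variable. For a set $\mathcal S$ of tetrahedra, define $W_{\mathcal S}$ in the same way, with $Df_\tau$ in place of $f_\tau$ for $\tau\in\mathcal S$.

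\begin{cor}\label{global}
For each $\rho>0$ there is a product $\Xi$ of finitely many factors of remote hyperplanes with the following properties. The functions $\Xi$ and
\[
C_{\mathcal S}=\Xi\prod_F\Gamma_F\prod_{\tau\notin\mathcal S}\frac{\alpha_\tau}{2N}\prod_{\tau\in\mathcal S}\frac{-\beta_\tau}{2N}
\]
are even in each variable, and are holomorphic in $(x,h)$ for $|x_e|\le\rho$ and $h$ near $0$. At the lattice points of this polydisc,
\[
\Xi\,W'=c_r\sum_{\mathcal S}C_{\mathcal S}W_{\mathcal S},
\]
where the constants $c_r$ satisfy $|c_r|\to1$.
\end{cor}

\begin{proof}
Let $\Xi$ be a high power of the product of the factors of all remote hyperplanes whose coefficients are below a large bound. Holomorphy and evenness follow from Proposition~\ref{sym}, because each face lies in two tetrahedra.

By parity it suffices to check the identity at $u=j+\frac12+\nu N$ with $\nu\in\Z^E$. We may assume that $u$ lies on none of our hyperplanes. Then $u=j'+\frac12+\nu N'$, where $j'=j-\nu$ is in the range for level $r+2$. The difference of two of the eight parameters of a tetrahedron takes values $d$, $d-a$ and $d+aN$ at $j$, $j'$ and $u$, with $a$ bounded. By our assumption either $a=0$ or $|d|>|a|$. So the eight parameters are in the same order for $j$ and $j'$. Either both colourings are inadmissible, or Proposition~\ref{local} applies.
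\end{proof}

We next identify the limit of the coefficients, using the volume formula of \cite{mu}. Let $l_1,\dots,l_6$ be the edge lengths of a hyperbolic tetrahedron $\tau(l)$. Let $T_i(l),Q_m(l)$ be the same sums as before, with $Q_4(l)=0$. The equation
\begin{equation}\label{quad}
\prod_m(1-\zeta e^{Q_m(l)})=\prod_i(1-\zeta e^{T_i(l)})
\end{equation}
has two non-zero roots $\zeta_\pm$, which are complex conjugate. Their discriminant is a unit times the determinant of the Gram matrix. The real part of the formula $\vol=V_l-\sum l_i\,\partial V_l/\partial l_i$ in \cite[Theorem~2.2]{mu} is
\begin{equation}\label{MU}
\sum_m\mathcal D(\zeta_\pm e^{Q_m(l)})-\sum_i\mathcal D(\zeta_\pm e^{T_i(l)})=\pm2\vol\tau(l),
\end{equation}
where $\mathcal D$ is the Bloch--Wigner dilogarithm.

\begin{prop}\label{limit}
Let $\alpha_0(x)$ and $\beta_0(x)$ be the limits of $\alpha/2N$ and $\beta/2N$ as $h\to0$. If $\tau(l)$ is a possibly degenerate hyperbolic tetrahedron, then at $x=-il/2$ and $c_e=-2\cosh l_e$ we have
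\[
|\alpha_0\pm\beta_0\sqrt{\mathcal P}|\le e^{\vol\tau(l)/\pi}.
\]
\end{prop}

\begin{proof}
The function $g(x/h)$ tends to $g_0(x)=\exp(\frac1\pi\int_0^xt\cot t\,dt)$. Let $R_0$ be the corresponding limit of $R$.

Take $j'=j$, with all $hj_e$ near $\pi/2$ and $\sin2hj_1$ bounded away from $0$. The terms $t(z)$ are then positive and strictly log-concave. They concentrate at a point $z_0$ where $A=B$ in the limit. So $f'/f\to-R_0(z_0)$, and the quotients $f_\pm/f$ converge locally uniformly. Hence $Df/f$ tends to a number $v$, and $D^2f/f\to v^2$. The relation $X_\tau^2\equiv\mathcal P$ gives $v^2=\mathcal P$, with $c_e=-2\cos2x_e$. By Proposition~\ref{local}, $-iR_0(z_0)$ is therefore a root of
\begin{equation}\label{char}
(\lambda-\alpha_0)^2=\beta_0^2\,\mathcal P.
\end{equation}

With $l=2ix$ and $\zeta=e^{-2ihz}$, the equation $A=B$ becomes \eqref{quad}, and on its solutions $R_0$ depends only on $(l,\zeta)$. The Gram determinant is not a square. So analytic continuation shows that both numbers $-iR_0(\zeta_\pm)$ are roots of \eqref{char}. For $s=2ix$ one has
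\[
2\pi\log|g_0(x)|=\mathcal D(e^s)+\Im s\,\log|1-e^s|-\tfrac14\Im s^2.
\]
We substitute $s=\log\zeta+Q_m(l)$ and $s=\log\zeta+T_i(l)$, and subtract. For real $l$ the last two terms cancel in the total, by \eqref{quad} and by $\sum Q_m(l)=\sum T_i(l)$. Now \eqref{MU} gives $|R_0(\zeta_\pm)|=e^{\pm\vol\tau(l)/\pi}$. For a non-degenerate tetrahedron these moduli differ, so we have found both roots of \eqref{char}. The degenerate case follows by continuity.
\end{proof}

\section{A relationship between growth rates and edge lengths}

For $\ep\in\R^E$ put
\[
\Lambda(\ep)=\limsup_{r\to\infty,\ 2hk\to\ep}h\log|Y(k)|.
\]
This function is upper semicontinuous, bounded above and even in each variable. Also $\mathrm{LTV}(M)\le\Lambda(0)$. One may think of $\ep_e$ as an angle deficit along $e$.

\begin{prop}\label{touch}
Let $\Psi$ be smooth, and let $\Lambda-\Psi$ have a finite local maximum at $\ep^*\in[0,\infty)^E$, where $\sum_{e\ni v}\ep_e^*<\pi$ for all $v$. Put $l=2\nabla\Psi(\ep^*)$. Assume that $l_e>0$ when $\ep^*_e>0$, and that $l_e=0$ when $\ep_e^*=0$. Then the following hold.
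\begin{enumerate}
\item For each $\tau$, the $l_e$ are the edge lengths of a possibly degenerate hyperbolic tetrahedron $\tau(l)$.
\item For each $v$ there is a random flat $SO(3)$-bundle on the punctured sphere $S_v$ whose monodromy at $e$ is a rotation by $\ep_e^*$, with the following property. Suppose that two edges of positive length form a corner of a face $F$ at $v$. Let $\theta$ be the angle of the hyperbolic triangle at this corner, and let $\hat\theta$ be the angle between the two oriented axes, compared along $F\cap S_v$. Then $\cos\theta=\E\cos\hat\theta$.
\item $\Lambda(\ep^*)\le\sum_\tau\vol\tau(l)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a weight.} Fix a small ball $U$ about $\ep^*$, and put
\[
\varphi(\ep)=\Lambda(\ep^*)+\tfrac12\,l\cdot(\ep-\ep^*)+K|\ep-\ep^*|^2,\qquad
\omega(\ep)=e^{-\varphi(\ep)/h}\prod_e\ep_e .
\]
We take $K$ so large that $\varphi\ge\Lambda+|\ep-\ep^*|^2$ everywhere. We also require that, outside $U$, $\omega$ is exponentially small against the trivial bound $e^{C/h}$ for our state sums. Let
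\[
\langle L\rangle_r=\sum_{2hk\in U}Y_L(k)\,\omega(2hk).
\]
The terms of $\langle\emptyset\rangle_r$ are non-negative, by \eqref{pos} and parity. Those outside any given neighbourhood of $\ep^*$ have an exponentially small sum, and $\limsup h\log\langle\emptyset\rangle_r=0$. By Proposition~\ref{bounded}, the moduli of the terms of $\langle L\rangle_r$ add up to $O(\langle\emptyset\rangle_r)$, apart from an exponentially small error.

For every $\eta>0$ the sequence $e^{\eta r}\langle\emptyset\rangle_r$ is unbounded. Taking its record values and letting $\eta\to0$, we find a sequence of levels along which
\begin{equation}\label{record}
\langle\emptyset\rangle_{r+2}=e^{o(r)},\qquad \langle\emptyset\rangle_{r+2}\ge(1-o(1))\langle\emptyset\rangle_r .
\end{equation}
From now on $r$ runs through this sequence.

\emph{Step 2: comparison of levels.} We claim that, with $\alpha_{0,\tau}$ and $\beta_{0,\tau}$ evaluated at $x_0=-il/2$,
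\begin{equation}\label{compare}
\bigl(e^{\Lambda(\ep^*)/\pi}+o(1)\bigr)\langle\emptyset\rangle_{r+2}
=\Bigl|\Bigl\langle\prod_\tau(\alpha_{0,\tau}-\beta_{0,\tau}X_\tau)\Bigr\rangle_r\Bigr| .
\end{equation}
Let $G(u)=\int\omega(\ep)e^{i\ep\cdot u}d\ep$. For real $x=hu$ we have $|G|\le\exp((C-|x|^2/5K)/h)$. Poisson summation gives, for each multi-index $m$,
\begin{equation}\label{poisson}
\sum_uW(u)\,x^mG(u)=(2ih)^{|E|}\sum_kY(k)\,\bigl((ih\partial)^m\omega\bigr)(2hk).
\end{equation}
The same formula holds for $W_{\mathcal S}$, with $Y_L$ for $L=\prod_{\tau\in\mathcal S}X_\tau$. It also holds for $W'$ and $Y'$, with $(2ih')^{|E|}$ and $2h'k$.

Apply Corollary~\ref{global} with a large $\rho$, and replace $\Xi$ and the $C_{\mathcal S}$ by their Taylor polynomials in $x$ of degree $\lfloor1/h\rfloor$. Their coefficients are $O(\rho^{-|m|})$. Multiply the identity by $G$ and sum over the whole lattice. Up to powers of $h$, the truncation error is $O(\rho^{-1/2h})$ where $\max|x_e|\le\sqrt\rho$, and the polynomials are $O(|x|^{1/h})$ elsewhere. So, if $\rho$ is large, the summed identity holds with error $O(e^{-1/h})$.

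We evaluate both sides by \eqref{poisson}. Only points with all $k_e\ne0$ contribute. At such points, Cauchy's estimate on a polydisc of radius $h|m|$ gives
\[
|(h\partial)^m\omega|\le e^{C(1+|\ep|)|m|}\,|\omega|\qquad(|m|\le1/h),
\]
with $C$ independent of $\rho$. Points with large $|\ep|$ are therefore negligible. On the remaining bounded region each of our polynomials multiplies $\omega$ by a bounded function, if $\rho$ is large. So only an arbitrarily small neighbourhood of $\ep^*$ matters.

For fixed $m$ with even entries, $(ih\partial)^m\omega/\omega\to x_0^m$ as $h\to0$ and $\ep\to\ep^*$. (When $\ep_e^*=0$, the derivative is odd in $\ep_e$, so division by $\ep_e$ is harmless.) By dominated convergence, each of $\Xi$ and $C_{\mathcal S}$ acts in the limit as multiplication by its limit value at $x_0$. At $x_0$ we have $|\Gamma_F|=1$, and the limit of $\Xi$ is not zero. Finally $1/h'=1/h+1/\pi$, so $\omega$ is $e^{\varphi/\pi}$ times the weight of level $r+2$. This proves \eqref{compare}.

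\emph{Step 3: the limit functional.} By \eqref{compare}, $\langle\emptyset\rangle_{r+2}=O(\langle\emptyset\rangle_r)$. Hence $\langle\emptyset\rangle_r=e^{o(r)}$. After passing to a subsequence, the limit
\[
\E(L)=\lim\,\langle L\rangle_r/\langle\emptyset\rangle_r
\]
exists for every $L$. It satisfies the skein relations at $h=0$. Shifting the summation index in \eqref{shift} gives
\begin{equation}\label{cosh}
\E(c_eL)=-2\cosh l_e\ \E(L).
\end{equation}

On the skein algebra of the punctured sphere $S_v$, the functional $\E$ is a limit of states. At $h=0$ this algebra is the ring of $SL_2(\mathbb C)$ characters, a loop corresponding to minus its trace \cite{ps}. Every loop can be represented by the partial closure of a braid, and so by an operator of norm at most $2$. This operator is self-adjoint up to $O(h)$. Hence $\E$ is integration against a probability measure on characters with values in $[-2,2]$, that is, on characters of $SU(2)$ representations. The meridian of $e$ has trace $2\cos(\ep_e^*/2)$. This defines the random bundle.

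\emph{Step 4: the triangles.} Let a face have edges $1,2,3$, where $1$ and $2$ meet at $v$. Add a strand of colour $n$ parallel to edge $3$. By \eqref{pos} and \eqref{cosh}, the limit of its averaged squared norm is $\chi_n(l_3)=\sinh((n+1)l_3)/\sinh l_3$. Slide the strand across the face. It is now obtained, by applying a cap at $S_v$, from two strands parallel to the edges $1$ and $2$. So $\chi_n(l_3)\le(n+1)\chi_n(l_1)\chi_n(l_2)$. Letting $n\to\infty$ gives $l_3\le l_1+l_2$.

Now let $l_1,l_2>0$ and $n=1$, and fuse the displaced strand with the edges $1$ and $2$. We obtain four orthogonal components, in which $k_1,k_2$ are changed by signs $\sigma_1,\sigma_2$. The squared norm of a component is $\langle Z,\Theta_{\sigma_1\sigma_2}Z\rangle$, where $Z$ is the vector with the changed colours and $\Theta_{\sigma_1\sigma_2}$ acts at $v$. On the subspace where the two edges fuse to colour $p-1$, this operator is the square of a recoupling coefficient with one entry equal to $1$ \cite{mv}. Up to $O(h)$ its value is
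\[
\frac{\cos hp-\cos h(k_1+k_2)}{2\sin hk_1\sin hk_2}
\]
if $\sigma_1=\sigma_2$, and one minus this if $\sigma_1\neq\sigma_2$. The product of the two meridians has half-trace $\cos hk_1\cos hk_2-\sin hk_1\sin hk_2\cos\hat\theta$. So the limit of $\Theta_{\sigma_1\sigma_2}$ is $\frac12(1-\sigma_1\sigma_2\cos\hat\theta)$. Summing against $\omega$ and shifting the index, we get
\[
2\cosh l_3=\sum_{\sigma_1,\sigma_2}e^{\sigma_1l_1+\sigma_2l_2}\,\frac{1-\sigma_1\sigma_2\,\E\cos\hat\theta}2 .
\]
This is the hyperbolic law of cosines with $\cos\theta=\E\cos\hat\theta$, and it proves (2).

If all six lengths of $\tau$ are positive, the matrix of cosines at one vertex is an average of Gram matrices. It is therefore a Gram matrix, and $\tau(l)$ exists. If one length vanishes, the triangle inequalities show that $\tau(l)$ is a triangle with a doubled vertex. This proves (1).

\emph{Step 5: the volume.} Put $n_\tau=4\cosh l_2\cosh l_5+4\cosh l_3\cosh l_6$. Apply \eqref{pos} to parallel copies of the tangles in \eqref{squares}, and use \eqref{cosh}. We see that $\E$ is non-negative on every product of factors $n_\tau\pm X_\tau$. By Hausdorff's moment theorem, $\E$ is given on polynomials in the $X_\tau$ by a probability measure. This measure is supported where $X_\tau^2=\mathcal P$ for all $\tau$. Now \eqref{record}, \eqref{compare} and Proposition~\ref{limit} give
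\[
e^{\Lambda(\ep^*)/\pi}\le\prod_\tau e^{\vol\tau(l)/\pi},
\]
which is (3).
\end{proof}

\section{Proof of the main theorem}

We call a Riemannian metric on $M$ \emph{pinched} if there is a $\delta>0$ with the following property: at each point, all sectional curvatures are within $\delta$ of $-K$ for some $K\in[0,1-C_0\delta]$. Here $C_0$ is an absolute constant, which is fixed in the proof of Proposition~\ref{bochner}. We shall show that $\Lambda(0)$ is essentially bounded by the volume $V$ of any pinched metric. The notation $o(1)$ now refers to a mesh size $a\to0$, and $\lesssim$ means inequality up to a constant factor.

\subsection*{A fine triangulation}

Cover all but $o(1)$ of the volume by disjoint, almost Euclidean cubes of side $\sqrt a$. Fill each with a body-centred cubic lattice of period $a$, and extend to a maximal $\frac23a$-separated set. Consider the points outside the cubes or within $100a$ of their boundaries. Move them one at a time, each by at most $\eta_0a$, to distance at least $\eta_1a$ from all lines, planes and spheres spanned by previously moved points within $10a$. Here $\eta_0$ is so small that such moves preserve the Delaunay triangulation of the lattice, and $\eta_1$ exists by a volume count. Both are absolute constants.

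The Delaunay complex of these points triangulates $M$; compare \cite{bdg}. After rescaling by $1/a$, its stars are $o(1)$-close to a fixed compact family of non-degenerate Euclidean stars with simple Voronoi cells. We call a vertex \emph{regular} if neither it nor a neighbour was among the points considered for moving. The cells of the other vertices have total volume $o(1)$.

At a vertex $v$, use normal coordinates to transfer the nearby vertices to the space of constant curvature $-K(v)$. Let $P_v$ be the Voronoi cell of $v$ in the Klein model centred at $v$. It is a simple Euclidean polytope. We denote its volume by $m_v$, its face areas by $A_e$, its unit normals by $n_e$ and its edge lengths by $\ell_F$. The angle $\gamma$ between adjacent normals is the angle of the triangle $F$ at $v$. For an edge of length $d_e$, put $\lambda_e=\sinh(\sqrt Kd_e)/\sqrt K$.

In constant curvature, the $P_v$ are the facets of one polyhedron circumscribed about the hyperboloid. So $A_e$ and $\ell_F$ do not depend on $v$. In our situation the models at neighbouring vertices therefore give the same $A_e,\ell_F,\gamma,\lambda_e$ up to a relative error $O(\delta a^2)$, with an absolute constant. We fix $A_e$ and $\lambda_e$ by choosing one end of each edge, and define
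\[
\|\ep\|^2=\frac1{3V}\sum_e\frac{\lambda_e}{A_e}\,\ep_e^2 .
\]
Note that $|\ep_e|\lesssim\|\ep\|\sqrt a$.

\subsection*{The Bochner inequality}

\begin{prop}\label{triangle}
Let a hyperbolic triangle have sides $l_1,l_2,l_3$, semiperimeter $p$, and angle $\theta$ opposite to $l_3$. Put $\Ex=l_3^2-l_1^2-l_2^2+2l_1l_2\cos\theta$ and $b=l_1l_2\sin\theta$. Then
\[
\mathrm{Area}^2\lesssim\Ex,\qquad b^2\lesssim(1+p)^2\,\Ex,\qquad \Ex=\bigl(\tfrac13+O(p^2)\bigr)b^2\quad(p\to0).
\]
\end{prop}

\begin{proof}
Let $p_i=p-l_i$ and $\phi(t)=\sinh t/t$. The half-angle formulae give
\[
\Ex=4p_1p_2\Bigl(1-\frac{\phi(p_1)\phi(p_2)}{\phi(p_1+p_3)\phi(p_2+p_3)}\Bigr),\qquad
b^2=4pp_1p_2p_3\,\frac{\phi(p)\prod\phi(p_i)}{\phi(l_1)^2\phi(l_2)^2}.
\]
The last claim follows by expansion. Since $(\log\phi)'(t)\gtrsim\min(1,t)$, we have $\Ex\gtrsim p_1p_2\min(1,p_3)\min(1,p)$. The first claim now follows from $\tan^2(\mathrm{Area}/4)=\tanh\frac p2\prod\tanh\frac{p_i}2$. For the second claim, use $b^2\le4l_1l_2p_1p_2$ when $p_3\ge1$, and $\phi(p)\le\phi(l_1+l_2)\le(1+p)\phi(l_1)\phi(l_2)$ when $p_3\le1$.
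\end{proof}

\begin{prop}\label{bochner}
Let $\mu$ range over a compact subset of $(0,\infty)$, and let $\ep\ge0$ have bounded norm. Put $y=\|\ep\|/\mu$, $s_e=\ep_e/(\mu A_e)$ and $l_e=\lambda_es_e$. Suppose that conclusions (1) and (2) of Proposition~\ref{touch} hold for $\ep$ and $l$. Then there is a $\sigma\ge0$ such that, uniformly,
\[
\sigma^4\le y^2+\mu\sigma^3+o(1),\qquad \sum_\tau\vol\tau(l)\le V\sigma^3+o(1).
\]
\end{prop}

\begin{proof}
We have $\sum A_e\lambda_es_e^2=3Vy^2$. At a vertex $v$ let $s=\max_{e\ni v}s_e$, so that $a^2s\lesssim\sqrt a$. In sums over the faces $F$ at $v$, the two edges of $F$ at $v$ are called $e$ and $e'$. Consider the random variable
\[
\mathcal Q_v=\sum_{F\ni v}\frac{\ell_F}{\sin\gamma}\bigl((s_e^2+s_{e'}^2)\cos\gamma-2s_es_{e'}\cos\hat\theta\bigr).
\]

\emph{Step 1: summing over faces.} If $e''$ is the third edge of $F$, then
\[
2\lambda_e\lambda_{e'}s_es_{e'}\,\E\cos\hat\theta=l_e^2+l_{e'}^2-l_{e''}^2+\Ex .
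\]
Add the contributions of the three corners of $F$, leaving the terms $\Ex$ aside. Let $\gamma_i$ be the angle opposite to edge $i$. In curvature $-K$, the law of sines shows that the coefficient of $\ell_Fs_1^2$ is
\[
\frac{\sin(\gamma_2+\gamma_3)-\sin\gamma_1}{\sin\gamma_2\sin\gamma_3}=\tfrac12Kd_1^2\cot\gamma_1+o(a^2).
\]
Now $\frac12d_1\cot\gamma_1$ is, to leading order, the signed distance from the midpoint of edge $1$ to the line of the Voronoi edge dual to $F$. Summing over the faces around an edge $e$ therefore gives $2KA_e\lambda_e+o(a^3)$. The change of model between vertices adds $O(\delta a^3)$. We choose $C_0$ large enough to absorb this, and obtain
\begin{equation}\label{sum}
\sum_v(\E\mathcal Q_v+\mathcal G_v)\le6Vy^2+o(1),\qquad
\mathcal G_v=\sum_{F\ni v}\frac{\ell_F\,\Ex}{\lambda_e\lambda_{e'}\sin\gamma}.
\end{equation}

\emph{Step 2: a lower bound at one vertex.} The sphere $S_v$ is triangulated as the link of $v$. Push each puncture $e$ slightly into an adjacent triangle $t(e)$, and trivialize the bundle along a spanning tree. Let $\xi_e\in\R^3$ be $s_e$ times the unit axis at $e$. Put $J_e=\mu A_e\xi_e$ and $\kappa=\sum|\xi_e\times\xi_{e'}|$, the sum being over all pairs. By orthogonal projection write $\xi_e=\Phi n_e+\zeta_e$, with $\Phi$ linear.

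Transport along an edge of the link is a word of bounded length in the rotations $\exp J_e$. So it moves each $\xi_e$ by $O(a^2\kappa)$. The product of all the $\exp J_e$, in a suitable order, is the identity. By the Campbell--Hausdorff formula, $|\sum A_e\xi_e|\lesssim a^4\kappa$. Expanding the transports, we get
\[
\mathcal Q_v=\mathcal Q^0(\xi)+\mathcal T(\xi)+O(a^5\kappa^2),\qquad
\mathcal T(\xi)=-2\sum_F\frac{\ell_F}{\sin\gamma}\,\xi_e\cdot(\mathsf a_{ee'}\times\xi_{e'}).
\]
Here $\mathcal Q^0$ is the form with trivial transports, and $\mathsf a$ is a $1$-cochain which is linear in the $J_e$. When $\sum J_e=0$, its coboundary on a triangle $t$ is $\pm\sum_{t(e)=t}J_e$.

In each coordinate, $\mathcal Q^0$ is minus the Hessian of the volume of $P_v$ with respect to its support numbers. We use Minkowski's quadratic inequality and its equality case for simple polytopes \cite[\S7.3]{sc}. They say that the kernel of $\mathcal Q^0$ consists of the linear functions of $n_e$, and that $\mathcal Q^0$ is positive definite, modulo this kernel, on the hyperplane $\sum A_e\xi_e=0$. Hence, for some constant $c_1>0$,
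\[
\mathcal Q^0(\xi)\ge2c_1a|\zeta|^2-O(a^5\kappa^2)-o(a^3s^2).
\]
The last term accounts for the choice of model for $A_e$, and it does so again below.

Let $p_t$ be the vertex of $P_v$ dual to $t$. The vector $\ell_F\,n_e\times n_{e'}/\sin\gamma$ is an edge $p_t-p_{t'}$ of $P_v$. Summation by parts gives
\[
\mathcal T(\Phi n)=\pm2\mu\sum_eA_e\,\Phi n_e\cdot(\cof\Phi)\,p_{t(e)}
=\pm2\mu\det\Phi\sum_eA_e\,n_e\cdot p_{t(e)}=\pm6\mu m_v\det\Phi .
\]
The form $\mathcal T$ is a combination of determinants with coefficients $O(a^3)$. So $|\mathcal T(\xi)-\mathcal T(\Phi n)|\lesssim a^3\kappa|\zeta|$. Altogether,
\begin{equation}\label{vertex}
\mathcal Q_v\ge c_1a|\zeta|^2-6\mu m_v|\det\Phi|-O(a^5\kappa^2)-o(a^3s^2).
\end{equation}

\emph{Step 3: the error terms.} Define $g_v$ by $6m_vg_v=\mathcal G_v+c_1a\,\E|\zeta|^2$. Put $b_F=s_es_{e'}\sin\theta/\sin\gamma$, and define $\hat b_F$ in the same way with $\hat\theta$. By Jensen's inequality, $\E\hat b_F^2\le b_F^2$. Let $t_F$ be the unit vector along the edge of $P_v$ dual to $F$. Then
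\begin{equation}\label{cof}
|(\cof\Phi)\,t_F|=\hat b_F+O(s|\zeta|+a^2s\kappa).
\end{equation}
The $t_F$ span $\R^3$ and $a^2s=o(1)$, so $\kappa\lesssim\sum\hat b_F+s|\zeta|$. Proposition~\ref{triangle} now gives
\begin{equation}\label{kappa}
\E\kappa^2\lesssim(1+as)^2g_v,\qquad \E(|\zeta|+a^2\kappa)^2\lesssim a^2g_v .
\end{equation}
In particular $a^5\,\E\kappa^2=o(m_vg_v)$. Define $\sigma$ by $V\sigma^4=\sum m_vg_v$. From \eqref{sum} and \eqref{vertex} we get
\begin{equation}\label{almost}
(1-o(1))V\sigma^4\le Vy^2+\mu\sum_vm_v\,\E|\det\Phi|+o(1).
\end{equation}

\emph{Step 4: determinants and volumes.} Call $v$ \emph{good} if it is regular and $as\le a^{1/8}$. At most $O(a^{-5/4})$ vertices have $as>a^{1/8}$. So the cells of the vertices that are not good have total volume $o(1)$.

If $as>a^{1/8}$, then $|\det\Phi|\lesssim\kappa^2/s$, and \eqref{kappa} gives $\E|\det\Phi|=o(g_v)$. Otherwise $|\det\Phi|\lesssim\kappa^{3/2}$ gives $\E|\det\Phi|\lesssim g_v^{3/4}$. For every tetrahedron, the isoperimetric inequality and Proposition~\ref{triangle} give $\vol\tau(l)\lesssim a^3\max_{v\in\tau}g_v^{3/4}$. By H\"older's inequality, the vertices that are not good, and the tetrahedra containing them, contribute $o(\sigma^3+\sigma^4)$ to $\sum m_v\E|\det\Phi|$ and to $\sum\vol\tau(l)$.

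Let $v$ be good. Write $|F|$ and $|\tau|$ for areas and volumes in $M$. The symmetry of the lattice gives
\[
\sum_{F\ni v}\ell_F|F|\,t_F\otimes t_F=(3+o(1))\,m_v\,\mathrm{Id},\qquad\sum_{\tau\ni v}|\tau|=(4+o(1))\,m_v .
\]
By Proposition~\ref{triangle}, $\mathcal G_v=(\frac23+o(1))\sum\ell_F|F|\,b_F^2$. The error in \eqref{cof} is $o(g_v^{1/2})$ in mean square. Hence $\E|\cof\Phi|^2\le(3+o(1))g_v$. Since $3|\det\Phi|^{4/3}\le|\cof\Phi|^2$, we obtain
\[
\E|\det\Phi|\le(1+o(1))\,g_v^{3/4}.
\]

To treat the volumes, regard $\Phi$ as a linear map $\boldsymbol\Phi$ from $\R^3$ to the Hilbert space of random vectors. For $\tau\ni v$, transport its three vectors $\xi_e$ into the corresponding triangle of the link. In the Hilbert space their Gram matrix is $(s_es_{e'}\cos\theta)$, and by \eqref{kappa} they differ from $\boldsymbol\Phi n_e$ by $O(ag_v^{1/2})$. The same argument as before gives $|\bigwedge^2\boldsymbol\Phi|^2\le(3+o(1))g_v$, and so $|\bigwedge^3\boldsymbol\Phi|\le(1+o(1))g_v^{3/4}$. As $\tau(l)$ has diameter $o(1)$, it follows that
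\[
\vol\tau(l)\le|\tau|\bigl((1+o(1))g_v^{3/4}+O(ag_v)\bigr).
\]

By H\"older's inequality, $\sum m_vg_v^{3/4}\le(1+o(1))V\sigma^3$. Thus both $\sum m_v\E|\det\Phi|$ and $\sum\vol\tau(l)$ are at most $V\sigma^3+o(\sigma^3+\sigma^4)$. Now \eqref{almost} shows that $\sigma$ is bounded, and both claims follow.
\end{proof}

\subsection*{A rough bound}

\begin{prop}\label{rough}
There is a constant $C$, depending only on the metric, with the following property. For each $t_0$ and all sufficiently small $a$, we have $\Lambda(\ep)\le C(1+\|\ep\|^2)$ whenever $\|\ep\|\le t_0$.
\end{prop}

\begin{proof}
For $B\subset M$, let $\nu(B)$ be the sum of $\ep_e^2/a$ over the edges meeting $B$. Then $\nu(M)\lesssim\|\ep\|^2$. Fix a smooth cubulation of $M$. Averaging over a compact family of small displacements, we may assume that its $2$-skeleton has $\nu\lesssim a\|\ep\|^2$. After a small isotopy, each edge meets each coordinate plane a bounded number of times.

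We subdivide the cubes repeatedly into boxes. The size $\rho$ of a box is the cube root of its coordinate volume. We cut a box $B$ across the middle third of its longest side, along a plane with $\nu\lesssim a\nu(B)/\rho$; such a plane exists by averaging. We stop when $\rho$ falls below a large constant times $a$. All the boxes have bounded shape. Put
\[
\mathcal E(B)=\rho\,\nu(B)+c_2\,\rho^2\nu(\partial B)/a .
\]
Each cut multiplies $\rho$ by at most $(2/3)^{1/3}$. So, if $c_2$ is small, there is a constant $\vartheta<1$ such that the two parts of $B$ satisfy $\mathcal E(B_1)+\mathcal E(B_2)\le\vartheta\,\mathcal E(B)$. The sum of $\mathcal E$ over all boxes is therefore $\lesssim\|\ep\|^2$. By the Cauchy--Schwarz inequality, the sum of $|\ep_e|$ over the crossings of $\partial B$ is $\lesssim\mathcal E(B)^{1/2}$.

Call a box \emph{light} if $\mathcal E(B)$ is below a small constant. Parts of light boxes are light, and for small $a$ the final boxes are light. The maximal light boxes tile $M$, and their number $n$ is $\lesssim1+\|\ep\|^2$.

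Let $2hk$ be near $\ep\ge0$. Up to powers of $r$, the number $Y(k)$ is the largest squared modulus of the invariant of the coloured $1$-skeleton in $M$ with unit vectors at its vertices. The part of this graph in a light box defines a vector in the Hilbert space of its boundary. For a final box the norm of this vector is at most a power of $r$, since the box meets a bounded number of edges, all of small colour. Joining two boxes is a composition of morphisms in the range where the forms are definite. So the same bound holds for every light box.

Now fuse the strands that cross each rectangle of contact between maximal light boxes. This writes the invariant as a combination of invariants of the dual graph of the tiling, with unit vectors at the vertices. The number of terms and the coefficients are bounded by powers of $r$. A box touches only a bounded number of boxes that are at least as large. So the dual graph lies in the $1$-skeleton of a triangulation with $O(n)$ tetrahedra. Applying \eqref{pos} and \eqref{trivial} to that triangulation gives $\Lambda(\ep)\lesssim n$.
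\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first show that $\mathrm{LTV}(M)\le V$ for a pinched metric. Fix $0<\eta<1$, and put
\[
\Omega(t)=1+\eta+\sqrt{t^2+\eta^2}+\eta t^2/10,\qquad\psi=\Omega^{3/2},\qquad\Psi(\ep)=V\psi(\|\ep\|).
\]
The function $\psi$ grows like $t^3$. By Proposition~\ref{rough} there is a $t_0$ such that $\Lambda<\Psi$ on the sphere $\|\ep\|=t_0$ for all small $a$.

Suppose that $\Lambda(0)>\Psi(0)$. Then $\Lambda-\Psi$ has a positive maximum over the ball $\|\ep\|\le t_0$ at an interior point $\ep^*$. By parity we may take $\ep^*\ge0$. With $t=\|\ep^*\|$ we compute
\[
2\frac{\partial\Psi}{\partial\ep_e}=\frac{\lambda_e\ep^*_e}{\mu A_e},\qquad
\mu=\frac t{\Omega^{1/2}\,\Omega'},\qquad y=\frac t\mu=\Omega^{1/2}\,\Omega'.
\]
Here $\mu$ is continuous and positive on $[0,t_0]$. So Propositions~\ref{touch} and~\ref{bochner} apply, and they give
\[
\psi\le\sigma^3+o(1),\qquad\sigma^4-\mu\sigma^3\le y^2+o(1).
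\]
The function $x^{4/3}-\mu x$ is increasing where it is positive. It follows that $\psi^{4/3}\le y^2+\mu\psi+o(1)$, that is,
\[
\Omega\le\Omega'^{\,2}+t/\Omega'+o(1).
\]
But $t/\Omega'\le\sqrt{t^2+\eta^2}$, and
\[
\Omega'^{\,2}\le(1+\eta t/5)^2\le1+\tfrac23\eta+\eta t^2/10.
\]
For small $a$ this is a contradiction. Hence $\mathrm{LTV}(M)\le\Lambda(0)\le(1+2\eta)^{3/2}V$, and we let $\eta\to0$.

Next let $M$ be closed and prime. We construct pinched metrics with volume arbitrarily close to $v_3\|M\|$. By geometrization, $M$ is glued along tori from hyperbolic and Seifert pieces, and $v_3\|M\|$ is the total volume of the hyperbolic pieces. Fix $\delta>0$.

On a Seifert piece take a metric which is invariant under the local circle actions and is a flat product near the boundary. Shrinking the fibres keeps the curvature bounded \cite{cg}. So, by first scaling up and then shrinking the fibres, we get curvature at most $\delta$ in modulus, with volume and boundary area as small as we wish.

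Far out in each cusp, use the metric $dt^2+e^{-2F(t)}ds^2$, where $ds^2$ is flat and $F'$ decreases slowly from $1$ to $0$. Its sectional curvatures lie between $-F'^2$ and $-F'^2+F''$. It ends in a flat product of arbitrarily small area.

It remains to join pairs of flat tori of small area. Shrink each by a slowly varying warping of the same kind, which costs a volume of at most $C(\delta)$ times its area. Then interpolate slowly between the two shapes. The length of the interpolation depends only on $\delta$ and the shapes, so its volume is negligible if the tori have been shrunk enough.

The resulting metric has volume at most $v_3\|M\|+\delta$, and it becomes pinched after scaling by $1+O(\delta)$. Letting $\delta\to0$ proves the theorem for closed prime manifolds.

Under connected sum, $\TV_r$ is multiplicative up to a harmless factor and $\|\cdot\|$ is additive. This settles all closed manifolds. For toroidal boundary we use \eqref{double} and $\|DM\|\le2\|M\|$.
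\end{proof}

\end{document}
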